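\documentclass[a4paper]{amsart}
\usepackage{microtype}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\renewcommand\phi{\varphi}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\def\torus{\mathbf{T}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}

\begin{document}

\title{Trilinear bias and zeros of systems of cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $r$ rational cubic forms in at least $360r^2$ variables have a common nontrivial rational zero.
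The previous bound was of order $r^4$.
We prove the same over $\Q_p$ for every prime $p$, whereas a bound of order $r^2$ was previously known only for $p \geq 5$.
The proofs use the theory of biased multilinear maps of finite abelian groups.
In that setting we show that if $F : A^3 \to B$ is a symmetric trilinear map and $B$ is generated by $r$ elements, then $F(x,x,x) = 0$ with probability at least $|B|^{-120r}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a field and $r$ a positive integer.
A zero of a system of forms is \emph{nontrivial} if it is not the zero vector.
We write $\gamma(K,r)$ for the supremum of those $n$ for which some system of $r$ cubic forms over $K$ in $n$ variables has no nontrivial zero in $K^n$.
Examples built from norm forms show that $\gamma(\Q,r)$ and $\gamma(\Q_p,r)$ are at least $9r$.

Birch \cite{birch} proved that $\gamma(\Q,r)$ is finite, and it is a long-standing problem to determine how fast it grows.
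Schmidt \cite{schmidt4} obtained the bound $(10r)^5$ by the circle method, and Dietmann \cite{dietmann08} improved this to $400000r^4$, which is the best bound we know of.

Much of the difficulty is local.
By the theorem of Ax and Kochen \cite{ax-kochen}, $\gamma(\Q_p,r) = 9r$ when $p$ is large in terms of $r$, but a rational zero requires solubility at every prime.
The best bound valid for all $p$ has been Schmidt's $\gamma(\Q_p,r) = O(r^3)$ \cite{schmidt3}.
Very recently Dietmann \cite{dietmann26} proved that
\begin{equation}
  \label{eq:dietmann}
  \gamma(\Q_p,r) \leq \frac{72r^2}{1 - \log 2/\log p} \qquad (p \geq 5).
\end{equation}
This leaves open whether quadratically many variables suffice at the primes $2$ and $3$, and whether they suffice over $\Q$.
We show that they do.

\begin{theorem}
  \label{thm:rational}
  Any $r$ cubic forms over $\Q$ in $n \geq 360r^2$ variables have a common nontrivial zero in $\Q^n$.
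\end{theorem}

\begin{theorem}
  \label{thm:p-adic}
  Let $p$ be any prime.
  Any $r$ cubic forms over $\Q_p$ in $n \geq 360r^2$ variables have a common nontrivial zero in $\Q_p^n$.
  If $p \geq 5$ then $n \geq 42r(r+1)$ suffices.
\end{theorem}

The last bound improves on \eqref{eq:dietmann} for every $r \geq 2$.
By restriction of scalars, $n \geq 360Dr^2$ suffices over any extension of $\Q$ or $\Q_p$ of degree $D$.
The true order of growth may well be linear in $r$, and we do not prove this.

Our starting point is Eberhard's work \cite{eberhard} on multilinear maps of abelian groups.
Let $\torus = \R/\Z$ and $e(t) = \exp(2\pi i t)$.
If $A$ is a finite abelian group and $\phi : A^3 \to \torus$ is trilinear, put
\[
  \bias(\phi) = \E_{x,y,z \in A}\, e(\phi(x,y,z)).
\]
For vector spaces this quantity was studied by Gowers and Wolf \cite{gowers-wolf} and Lovett \cite{lovett}, and a map of large bias is known to have small rank.
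The idea of \cite{eberhard} is to treat a general abelian group one elementary abelian layer at a time.
Bias is inherited by the layer, the vector space theorem applies there, and the resulting decomposition is lifted and used to simplify the map.
We apply this procedure to the diagonal of a trilinear map.
Its most direct outcome is the following density theorem.

\begin{theorem}
  \label{thm:density}
  Let $A$ and $B$ be finite abelian groups, with $B$ generated by $r$ elements, and let $F : A^3 \to B$ be symmetric and trilinear.
  Then
  \[
    \P_{x \in A}(F(x,x,x) = 0) \geq |B|^{-120r}.
  \]
\end{theorem}

Over $\Z_p$ the procedure becomes a version of $p$-adic minimization, which was used for quadratic systems by Birch and Lewis \cite{birch-lewis} and Heath-Brown \cite{heath-brown}.
Two features make the primes $2$ and $3$ harmless.
First, we minimize the trilinear map and not the cubic forms.
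Second, we do not estimate the individual exponential sums of modulus $p$, about which differencing says nothing when $p \mid 6$.
Their total is bounded below by Warning's theorem.

To reach $\Q$ we use the fact that the minimization terminates for every semistable system.
Semistability does not depend on the field, so one hypothesis gives a nonsingular zero at every prime.
It also makes the singular locus small enough for a theorem of Rydin Myerson \cite{myerson} to apply.
Unstable systems are handled by induction, using a theorem of Kempf \cite{kempf}.

\section{Bias of trilinear maps}

In this section $A$ is a finite abelian $p$-group and $\phi : A^3 \to \torus$ is trilinear.
Averaging first over $z$ gives
\begin{equation}
  \label{eq:kernel}
  \bias(\phi) = \P_{x,y}(\phi(x,y,\cdot) \equiv 0).
\end{equation}
In particular $\bias(\phi) \in (0,1]$, and the bias is unchanged if $\phi$ is multiplied by an integer prime to $p$.
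We begin with Weyl's inequality.

\begin{lemma}
  \label{lem:weyl}
  If $\phi$ is symmetric then
  \[
    |\E_x e(\phi(x,x,x))|^4 \leq \bias(6\phi)
    \quad \text{and} \quad
    \P_x(3\phi(x,x,\cdot) \equiv 0)^2 \leq \bias(6\phi).
  \]
\end{lemma}
\begin{proof}
  The second difference of $\phi(x,x,x)$ in the directions $h, h'$ is $6\phi(x,h,h')$ plus a term independent of $x$.
  Squaring, and then applying Cauchy--Schwarz, we get
  \[
    |\E_x e(\phi(x,x,x))|^4 \leq \E_{h,h'} |\E_x e(6\phi(x,h,h'))|.
  \]
  The inner average is $0$ or $1$, so the right-hand side is $\bias(6\phi)$.
  Similarly, the probability in the second inequality equals $\E_{x,z} e(3\phi(x,x,z))$, and its square is at most
  \[
    \E_z |\E_x e(3\phi(x,x,z))|^2 \leq \E_{z,h} |\E_x e(6\phi(x,h,z))| = \bias(6\phi). \qedhere
  \]
\end{proof}

The next lemma passes from $A$ to the vector space $A/pA$.
Its main step is a case of \cite[Lemma~2.2]{eberhard}.
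For related estimates modulo prime powers see \cite{kazhdan-ziegler}.

\begin{lemma}
  \label{lem:layers}
  Suppose $p^j\phi = 0$, where $j \geq 1$, and let $\psi = p^{j-1}\phi$.
  Then
  \[
    \bias(\phi) \leq \bias(\psi)^{\lceil j/2 \rceil}.
  \]
\end{lemma}
\begin{proof}
  We may assume $j \geq 2$.
  Let $x,y,u,v \in A$ be independent and uniform.
  By \eqref{eq:kernel}, $\bias(\phi)$ is the probability that
  \begin{equation}
    \label{eq:shifted}
    \phi(x+pu, y+pv, \cdot) \equiv 0.
  \end{equation}
  Since $p\psi = 0$, this event implies $\psi(x,y,\cdot) \equiv 0$.

  Fix $x$ and $y$.
  For each $v$, the set of $u$ satisfying \eqref{eq:shifted} is either empty or a coset of the subgroup $\{u : \phi(pu,y+pv,\cdot) \equiv 0\}$.
  Hence replacing $x$ by $0$ cannot decrease the probability of \eqref{eq:shifted} over $(u,v)$.
  For the same reason we may then replace $y$ by $0$, and the probability becomes $\bias(p^2\phi)$.
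  Thus
  \[
    \bias(\phi) \leq \bias(\psi) \bias(p^2\phi).
  \]
  This proves the case $j = 2$.
  For $j \geq 3$ apply induction to $p^2\phi$, with $j-2$ in place of $j$.
\end{proof}

\begin{corollary}
  \label{cor:six}
  If $p^j\phi = 0$ and $j \geq 2$ then $\bias(6\phi) \leq \bias(p^{j-1}\phi)^{\lfloor j/2 \rfloor}$.
\end{corollary}
\begin{proof}
  If $p \geq 5$ then $\bias(6\phi) = \bias(\phi)$, and Lemma~\ref{lem:layers} applies.
  Otherwise $\bias(6\phi) = \bias(p\phi)$, and we apply that lemma to $p\phi$ with $j-1$ in place of $j$.
\end{proof}

We say that a trilinear map \emph{vanishes on} a subgroup $W$ if it is zero on $W \times W \times W$.
In characteristic $2$ or $3$ this is stronger than the vanishing of the diagonal.

The last ingredient is the vector space theorem.
Linear bounds of this kind are due to Adiprasito, Kazhdan and Ziegler \cite{akz} and to Cohen and Moshkovitz \cite{cohen-moshkovitz}.
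As we need an explicit constant for every $p$, we include a proof.
It follows the approach of Lampert \cite{lampert}, and its last step is the comparison of commutative and noncommutative rank from \cite{fortin-reutenauer}.
Put
\[
  c_p = 1 + \frac{2p}{p-1},
\]
so that $c_p \leq 5$ always, and $c_p \leq 7/2$ if $p \geq 5$.

\begin{lemma}
  \label{lem:rank}
  Let $T$ be a symmetric trilinear form on $V = \F_p^n$, and suppose $\bias(T/p) = p^{-a}$.
  Then $T$ vanishes on a subspace of codimension at most $c_p a$.
\end{lemma}
\begin{proof}
  Let $\rho(x)$ be the rank of the bilinear form $T(x,\cdot,\cdot)$.
  Choose $(x,y)$ uniformly among the pairs with $T(x,y,\cdot) = 0$.
  By \eqref{eq:kernel}, each value of $x$ occurs with probability $p^{a-\rho(x)-n}$.
  Hence $\E\, p^{\rho(x)-a} = 1$, and $\E \rho(x) \leq a$ by Jensen's inequality.
  By symmetry $\E \rho(y) \leq a$.
  Given $y$, the vector $x$ is uniform in the subspace $\{x : T(x,y,\cdot) = 0\}$, which has codimension $\rho(y)$.
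  By fixing a suitable $y$ we obtain a subspace $U$ with
  \begin{equation}
    \label{eq:U}
    \codim U + \frac{2p}{p-1}\, \E_{x \in U} \rho(x) \leq c_p a.
  \end{equation}

  Let $\bar U \leq \bar V$ be the corresponding spaces over $\overline{\F}_p$, and let $R$ be the maximum of $\rho$ on $\bar U$.
  Some $R \times R$ minor of $T(x,\cdot,\cdot)$ is a nonzero polynomial of degree $R$ on $U$, and it vanishes at $x$ to order at least $R - \rho(x)$.
  By the Schwartz--Zippel lemma with multiplicities \cite{dkss}, the average order of vanishing of a nonzero polynomial of degree $R$ at the points of an $\F_p$-vector space is at most $R/p$.
  Therefore
  \begin{equation}
    \label{eq:R}
    R \leq \frac{p}{p-1}\, \E_{x \in U} \rho(x).
  \end{equation}

  Call a pair $(Y,Z)$ of subspaces of $\bar V$ \emph{null} if $T(\bar U,Y,Z) = 0$.
  Choose $x_0 \in \bar U$ with $\rho(x_0) = R$, and let $N$ be the radical of $T(x_0,\cdot,\cdot)$.
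  Then $(N,N)$ is null.
  Indeed, suppose $T(x,y,z) \neq 0$ with $x \in \bar U$ and $y,z \in N$.
  Bordering a nonzero $R \times R$ minor by $y$ and $z$ gives a minor of $T(x_0+tx,\cdot,\cdot)$ of size $R+1$ in which the coefficient of $t$ is nonzero.
  This contradicts the definition of $R$.

  Consider the null pairs minimizing $\codim Y + \codim Z$.
  The minimum is at most $2R$.
  If $(Y,Z)$ and $(Y',Z')$ are minimizers, then $(Y+Y', Z \cap Z')$ and $(Y \cap Y', Z+Z')$ are null and have the same total codimension, so they too are minimizers.
  Hence there is a unique minimizer $(Y,Z)$ with $Y$ as large as possible, and by uniqueness it is defined over $\F_p$.
  Now $T$ vanishes on $U \cap Y \cap Z$, which has codimension at most $c_p a$ in $V$ by \eqref{eq:U} and \eqref{eq:R}.
\end{proof}

\section{The density theorem}

We first treat maps with no biased layer.
We use Warning's second theorem \cite{warning}, which implies that $r$ cubic forms over $\F_p$ vanish simultaneously at a proportion at least $p^{-3r}$ of all points.

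\begin{proposition}
  \label{prop:count}
  Let $A$ and $B$ be finite abelian $p$-groups, where $B$ has rank $r \geq 1$, and let $F : A^3 \to B$ be symmetric and trilinear.
  Suppose that $\bias(\chi \circ F) \leq p^{-24r}$ for every homomorphism $\chi : B \to \torus$ of order $p$.
  Then
  \[
    \P_x(F(x,x,x) = 0) \geq \frac{p^{-2r}}{3|B|}.
  \]
\end{proposition}
\begin{proof}
  Let $S(\chi) = \E_x e(\chi(F(x,x,x)))$, so that
  \[
    |B|\, \P_x(F(x,x,x) = 0) = \sum_{\chi} S(\chi).
  \]
  The characters with $p\chi = 0$ are those of $B/pB \cong \F_p^r$.
  Modulo $pB$, the map $x \mapsto F(x,x,x)$ is a system of $r$ cubic forms on $A/pA$.
  By Warning's theorem,
  \[
    \sum_{p\chi = 0} S(\chi) = p^r\, \P_x(F(x,x,x) \in pB) \geq p^{-2r}.
  \]
  Every other character has order $p^{2i}$ or $p^{2i+1}$ for some $i \geq 1$.
  For given $i$ there are at most $p^{(2i+1)r}$ such characters, and each satisfies $|S(\chi)| \leq p^{-6ri}$ by Lemma~\ref{lem:weyl} and Corollary~\ref{cor:six}.
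  Their total contribution has absolute value at most
  \[
    \sum_{i \geq 1} p^{r-4ri} = \frac{p^{-3r}}{1-p^{-4r}} \leq \frac{8}{15}\, p^{-2r}. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
  Both sides of the inequality factor over the primary components, so we may assume that $A$ and $B$ are $p$-groups.
  We use induction on $|B|$, the case $B = 0$ being trivial.
  We may take $r$ to be the rank of $B$.

  If Proposition~\ref{prop:count} applies then, since $|B| \geq p^r$, the probability is at least $|B|^{-3}/3 \geq |B|^{-5}$.
  Otherwise $\bias(\chi \circ F) > p^{-24r}$ for some $\chi$ of order $p$.
  The map $\chi \circ F$ is defined on $A/pA$, so by Lemma~\ref{lem:rank} it vanishes on a subgroup $A' \leq A$ of index at most $p^{120r}$.
  Thus $F$ maps $(A')^3$ into $\ker \chi$, which has order $|B|/p$ and rank at most $r$.
  By induction
  \[
    \P_{x \in A}(F(x,x,x) = 0) \geq p^{-120r} (|B|/p)^{-120r} = |B|^{-120r}. \qedhere
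  \]
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic zeros}

Let $K$ have characteristic zero.
A system of $r$ cubic forms in $n$ variables can be written uniquely as $f(x) = T(x,x,x)$, with $T : (K^n)^3 \to K^r$ symmetric and trilinear.
We refer to $T$ itself as a \emph{system}, and write $T_\lambda = \lambda \cdot T$ for $\lambda \in K^r$.
The Jacobian of $f$ at $x$ is the linear map $J(x) = 3T(x,x,\cdot)$.
A zero $x$ is \emph{nonsingular} if $J(x)$ has rank $r$, and such a zero is nontrivial.

Two systems are \emph{equivalent} if one is obtained from the other by the action
\[
  T^{g,h}(x,y,z) = h\,T(gx,gy,gz) \qquad (g \in \GL_n(K),\ h \in \GL_r(K)).
\]
Call $T$ \emph{semistable} if $I(T) \neq 0$ for some homogeneous polynomial $I$ of degree $D > 0$ which is invariant under $\SL_n \times \SL_r$.
We may take $I$ to have integer coefficients, and semistability is unaffected by extending $K$.
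Considering scalar matrices shows that
\begin{equation}
  \label{eq:invariant}
  I(T^{g,h}) = (\det g)^{3D/n} (\det h)^{D/r} I(T).
\end{equation}

We need the following case of Kempf's theorem \cite{kempf}.
If $T$ is not semistable, then there is a one-parameter subgroup of $\SL_n \times \SL_r$, defined over $K$, along which $T$ tends to $0$.

\begin{lemma}
  \label{lem:reduction}
  Let $c$ be a nondecreasing positive function.
  Suppose that, for all $r$, every semistable system over $K$ with $n/r \geq c(r)$ has a nontrivial zero over $K$.
  Then so does every system over $K$ with $n/r \geq c(r)$.
\end{lemma}
\begin{proof}
  We use induction on $r$, and assume that $T$ is not semistable.
  Diagonalize the subgroup given by Kempf's theorem.
  We obtain bases $e_1,\dots,e_n$ of $K^n$ and $\lambda_1,\dots,\lambda_r$ of $K^r$, and integers $\alpha_i, \beta_j$ with $\sum_i \alpha_i = \sum_j \beta_j = 0$, such that
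  \[
    T_{\lambda_j}(e_a,e_b,e_c) = 0 \quad \text{whenever} \quad \alpha_a + \alpha_b + \alpha_c \leq \beta_j.
  \]
  For $\theta \in \R$ let
  \[
    W_\theta = \langle e_i : 3\alpha_i \leq \theta \rangle,
    \qquad
    \Lambda_\theta = \langle \lambda_j : \beta_j \geq \theta \rangle.
  \]
  Then $T_\lambda$ vanishes on $W_\theta$ for every $\lambda \in \Lambda_\theta$.
  The step function
  \[
    \delta(\theta) = \frac{\dim W_\theta}{n} + \frac{\dim \Lambda_\theta}{r} - 1
    = \frac{\#\{i : 3\alpha_i \leq \theta\}}{n} - \frac{\#\{j : \beta_j < \theta\}}{r}
  \]
  has compact support and integral $\frac1r \sum_j \beta_j - \frac3n \sum_i \alpha_i = 0$.

  We claim that $\delta$ is positive somewhere.
  If not, it vanishes at all but finitely many points.
  Let $\theta_0 = \min_i 3\alpha_i$.
  Since $\delta$ vanishes just to the left of $\theta_0$, no $\beta_j$ is less than $\theta_0$.
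  But then $\delta(\theta_0) > 0$, a contradiction.

  Choose $\theta$ with $\delta(\theta) > 0$ and put $s = \dim \Lambda_\theta$.
  Then $s \geq 1$ and $\dim W_\theta > n(r-s)/r$.
  If $s = r$, any nonzero vector in $W_\theta$ is a zero of $f$.
  Otherwise it remains to find a zero of $r-s$ cubic forms on $W_\theta$.
  This is possible by induction, because
  \[
    \frac{\dim W_\theta}{r-s} > \frac nr \geq c(r) \geq c(r-s). \qedhere
  \]
\end{proof}

The next lemma is the analogue of the inductive step in Theorem~\ref{thm:density}.
The valuation of an invariant takes the place of the order of $B$.

\begin{lemma}
  \label{lem:minimal}
  Let $O$ be a discrete valuation ring of characteristic zero with valuation $v$, uniformizer $\pi$ and residue field $k$.
  Let $T$ be a system with coefficients in $O$ and $I(T) \neq 0$.
  Suppose that $v(I(T))$ is minimal among all equivalent systems with coefficients in $O$.
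  If $\lambda \in k^r$ is nonzero and $T_\lambda \bmod \pi$ vanishes on a subspace of $k^n$ of codimension $t$, then $t \geq n/(3r)$.
\end{lemma}
\begin{proof}
  After acting by $\GL_n(O) \times \GL_r(O)$, we may assume that $\lambda = (1,0,\dots,0)$ and that the subspace is $x_1 = \cdots = x_t = 0$.
  Let $g = \diag(\pi,\dots,\pi,1,\dots,1)$, with $t$ entries $\pi$, and let $h = \diag(\pi^{-1},1,\dots,1)$.
  Then $T^{g,h}$ has coefficients in $O$.
  By \eqref{eq:invariant} and minimality, $3Dt/n - D/r \geq 0$.
\end{proof}

\begin{proposition}
  \label{prop:local}
  Let $T$ be a semistable system over $\Q_p$.
  Suppose that $n \geq 360r^2$, or that $p \geq 5$ and $n \geq 42r(r+1)$.
  Then $f$ has a nonsingular zero over $\Q_p$.
\end{proposition}
\begin{proof}
  Replace $T$ by an equivalent system satisfying the hypothesis of Lemma~\ref{lem:minimal} with $O = \Z_p$.
  Call $\lambda \in \Z_p^r$ \emph{primitive} if it is nonzero modulo $p$.
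  By Lemmas~\ref{lem:minimal} and~\ref{lem:rank},
  \begin{equation}
    \label{eq:unbiased}
    \bias(T_\lambda/p) \leq p^{-n/(3rc_p)} \qquad (\lambda \text{ primitive}).
  \end{equation}

  Suppose first that $n \geq 360r^2$, so the right-hand side of \eqref{eq:unbiased} is at most $p^{-24r}$.
  Let $x$ be uniform in $\Z_p^n$.
  Proposition~\ref{prop:count}, with $A = (\Z/p^3\Z)^n$ and $B = (\Z/p^3\Z)^r$, gives
  \[
    \P(f(x) \equiv 0 \bmod p^3) \geq p^{-5r}/3.
  \]
  For primitive $\lambda$, Lemma~\ref{lem:weyl} and Corollary~\ref{cor:six} applied to $\phi = T_\lambda/p^2$ give
  \[
    \P(\lambda \cdot J(x) \equiv 0 \bmod p^2) \leq p^{-12r}.
  \]
  There are at most $p^{2r}$ choices of $\lambda$ modulo $p^2$, and $p^{-10r} < p^{-5r}/3$.
  Hence there is some $x$ such that $f(x) \equiv 0 \pmod{p^3}$ and $\lambda \cdot J(x) \not\equiv 0 \pmod{p^2}$ for every primitive $\lambda$.

  By Smith normal form, the second condition means that $J(x)M = p \cdot \mathrm{Id}$ for some $n \times r$ matrix $M$ over $\Z_p$.
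  Therefore
  \[
    p^{-3} f(x + p^2Mw) = p^{-3}f(x) + w + pG(w) \qquad (w \in \Z_p^r),
  \]
  where $G$ is a polynomial map with coefficients in $\Z_p$.
  By Hensel's lemma this vanishes for some $w$.
  The zero $x' = x + p^2Mw$ is nonsingular, because $J(x')M \equiv p \cdot \mathrm{Id} \pmod{p^2}$.

  Now suppose that $p \geq 5$ and $n \geq 42r(r+1)$.
  By \eqref{eq:unbiased}, $\bias(6T_\lambda/p) \leq p^{-4r-4}$ for every primitive $\lambda$.
  Let $x$ be uniform in $\F_p^n$.
  Fourier expansion and the first part of Lemma~\ref{lem:weyl} give
  \[
    \P(f(x) = 0) \geq p^{-r}(1 - p^r p^{-r-1}) \geq \tfrac45\, p^{-r}.
  \]
  By the second part, $J(x)$ has rank less than $r$ with probability at most $p^r p^{-2r-2}$.
  Thus there is a nonsingular zero modulo $p$, and it lifts by Hensel's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p-adic}]
  Combine Proposition~\ref{prop:local} with Lemma~\ref{lem:reduction}, taking $c(r) = 360r$ or $c(r) = 42(r+1)$.
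\end{proof}

\section{Rational zeros}

Let $T$ be a system over $\Q$.
Call a subspace $E \leq \Q^n$ \emph{smooth} if, at every nontrivial zero $x \in E \otimes \C$ of $f$, the restriction of $J(x)$ to $E \otimes \C$ has rank $r$.
When $\dim E > r$, this says that $f$ defines a smooth complete intersection in the projective space of $E$.
The asymptotic formula of Rydin Myerson contains the following Hasse principle.

\begin{theorem}[\cite{myerson}]
  \label{thm:myerson}
  Suppose that $r$ rational cubic forms in $m \geq 25r$ variables define a smooth complete intersection in projective $(m-1)$-space.
  If they have a nontrivial zero over $\R$ and over every $\Q_p$, then they have a nontrivial rational zero.
\end{theorem}

We will apply this to a smooth subspace of dimension $26r+1$.
Let $\Sigma \subseteq \C^n$ be the cone of singular zeros of $f$.
The tangent space argument in the next lemma is known; compare \cite{akz}.

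\begin{lemma}
  \label{lem:singular}
  If $T$ is semistable then $\codim \Sigma \geq n/(3r) - r + 1$.
\end{lemma}
\begin{proof}
  Let $\lambda \in \C^r$ be nonzero, and let $Z$ be an irreducible component of $\{x : T_\lambda(x,x,\cdot) = 0\}$.
  Let $x(t)$ be an analytic curve in $Z$ passing through a smooth point of $Z$ at $t = 0$.
  Differentiating twice gives
  \[
    T_\lambda(x,x',\cdot) = 0,
    \qquad
    T_\lambda(x',x',\cdot) + T_\lambda(x,x'',\cdot) = 0.
  \]
  Evaluate the first identity at $x''$ and the second at $x'$.
  It follows that $T_\lambda(x',x',x') = 0$.
  By polarization, $T_\lambda$ vanishes on the tangent space of $Z$ at $x(0)$.

  Now apply Lemma~\ref{lem:minimal} with $O = \C[[\pi]]$.
  Its hypothesis holds because $I(T)$ is a unit, so $\codim Z \geq n/(3r)$.
  Every point of $\Sigma$ lies in such a set $Z$, and $\lambda$ ranges over a projective space of dimension $r-1$.
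\end{proof}

\begin{lemma}
  \label{lem:bertini}
  Let $E$ be a smooth subspace, possibly zero, and suppose that $\dim E + s \leq \codim \Sigma$.
  Then the tuples $(w_1,\dots,w_s)$ for which $E + \langle w_1,\dots,w_s \rangle$ is smooth of dimension $\dim E + s$ are the rational points of a nonempty Zariski open set.
\end{lemma}
\begin{proof}
  The condition is open because projective space is complete.
  To show that it can be satisfied, it is enough by induction to treat $s = 1$.
  Write $E_\C = E \otimes \C$.
  The image of $\Sigma$ in $\C^n/E_\C$ is not dense, so for general $w$ the space $E_\C + \C w$ contains no point of $\Sigma$ outside $E_\C$.
  Apply generic smoothness to the projection to $\C^n/E_\C$ of the variety of nonsingular zeros.
  It shows that for general $w$ this variety meets $E_\C + \C w$ transversally at all points outside $E_\C$.
  At nontrivial zeros in $E_\C$ the rank condition already holds on $E_\C$.
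\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
  By Lemma~\ref{lem:reduction} we may assume that $T$ is semistable.
  Lemma~\ref{lem:singular} then gives $\codim \Sigma \geq 119r+1$.
  By Lemma~\ref{lem:bertini} there is a smooth subspace $E_0$ of dimension $25r$.
  The forms cut out in its projective space a smooth complete intersection of positive dimension, which is geometrically irreducible.
  By the Lang--Weil estimate and Hensel's lemma, $f$ has a nontrivial zero in $E_0 \otimes \Q_p$ for all $p$ outside a finite set $S$.

  Let $p \in S$.
  The system is semistable over $\Q_p$, so Proposition~\ref{prop:local} gives a nonsingular zero $x_p \in \Q_p^n$.
  Choose $y_{p,1},\dots,y_{p,r} \in \Q_p^n$ whose images under $J(x_p)$ form a basis of $\Q_p^r$.
  By the implicit function theorem, if $(w_0,\dots,w_r)$ is sufficiently close to $(x_p,y_{p,1},\dots,y_{p,r})$, then $f$ has a nontrivial $p$-adic zero of the form
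  \[
    w_0 + t_1w_1 + \cdots + t_rw_r.
  \]
  By weak approximation there are rational vectors $w_0,\dots,w_r$ which are this close for all $p \in S$ at once, and they may be chosen in any given nonempty Zariski open set.
  By Lemma~\ref{lem:bertini} we may therefore arrange that
  \[
    E = E_0 + \langle w_0,\dots,w_r \rangle
  \]
  is smooth of dimension $26r+1$.

  The restriction of $f$ to $E$ now has a nontrivial zero over every $\Q_p$.
  It has one over $\R$ by the Borsuk--Ulam theorem, since $f$ is odd and $\dim E > r$.
  By Theorem~\ref{thm:myerson} it has one over $\Q$.
\end{proof}

The two factors of $r$ in our bounds have different sources.
Semistability only gives each member of the system rank at least $n/(3r)$, while Proposition~\ref{prop:count} needs rank of order $r$ in order to sum over all characters.
A linear bound would have to take account of how many members have small rank.
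Many of them can have small rank without sharing linear factors, as in the system $\sum_{i \leq t} q_i(x) y_{ij}$ $(1 \leq j \leq r)$ with fixed quadratic forms $q_i$.
The following questions remain open.

\begin{problem}
  \leavevmode
  \begin{enumerate}[(1)]
    \item Can the exponent $120r$ in Theorem~\ref{thm:density} be replaced by an absolute constant?
    \item Is $\gamma(\Q_p,r) = O(r)$, uniformly in $p$?
    \item Is $\gamma(\Q,r) = o(r^2)$?
  \end{enumerate}
\end{problem}

\begin{thebibliography}{99}

\bibitem{akz}
K.~Adiprasito, D.~Kazhdan and T.~Ziegler,
\emph{On the Schmidt and analytic ranks for trilinear forms},
arXiv:2102.03659.

\bibitem{ax-kochen}
J.~Ax and S.~Kochen,
\emph{Diophantine problems over local fields I},
Amer. J. Math. \textbf{87} (1965), 605--630.

\bibitem{birch}
B.~J. Birch,
\emph{Homogeneous forms of odd degree in a large number of variables},
Mathematika \textbf{4} (1957), 102--105.

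\bibitem{birch-lewis}
B.~J. Birch and D.~J. Lewis,
\emph{Systems of three quadratic forms},
Acta Arith. \textbf{10} (1965), 423--442.

\bibitem{cohen-moshkovitz}
A.~Cohen and G.~Moshkovitz,
\emph{Structure vs.\ randomness for bilinear maps},
Discrete Anal. (2022), Paper No.~12.

\bibitem{dietmann08}
R.~Dietmann,
\emph{Systems of cubic forms},
J. Lond. Math. Soc. (2) \textbf{77} (2008), 666--686.

\bibitem{dietmann26}
R.~Dietmann,
\emph{Systems of cubic forms over $p$-adic fields},
arXiv:2611.39908.

\bibitem{dkss}
Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan,
\emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers},
SIAM J. Comput. \textbf{42} (2013), 2305--2328.

\bibitem{eberhard}
S.~Eberhard,
\emph{Biased multilinear maps of abelian groups},
arXiv preprint, August 2021.

\bibitem{fortin-reutenauer}
M.~Fortin and C.~Reutenauer,
\emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank},
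S\'em. Lothar. Combin. \textbf{52} (2004), Art.~B52f.

\bibitem{gowers-wolf}
W.~T. Gowers and J.~Wolf,
\emph{Linear forms and higher-degree uniformity for functions on $\F_p^n$},
Geom. Funct. Anal. \textbf{21} (2011), 36--69.

\bibitem{heath-brown}
D.~R. Heath-Brown,
\emph{Zeros of systems of $\mathfrak p$-adic quadratic forms},
Compos. Math. \textbf{146} (2010), 271--287.

\bibitem{kazhdan-ziegler}
D.~Kazhdan and T.~Ziegler,
\emph{Applications of algebraic combinatorics to algebraic geometry},
Indag. Math. \textbf{32} (2021), 1412--1428.

\bibitem{kempf}
G.~R. Kempf,
\emph{Instability in invariant theory},
Ann. of Math. (2) \textbf{108} (1978), 299--316.

\bibitem{lampert}
A.~Lampert,
\emph{Slice rank and analytic rank for trilinear forms},
arXiv preprint, 2024.

\bibitem{lovett}
S.~Lovett,
\emph{The analytic rank of tensors and its applications},
Discrete Anal. (2019), Paper No.~7.

\bibitem{myerson}
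S.~L. Rydin Myerson,
\emph{Systems of cubic forms in many variables},
J. Reine Angew. Math. \textbf{757} (2019), 309--328.

\bibitem{schmidt3}
W.~M. Schmidt,
\emph{On cubic polynomials III. Systems of $p$-adic equations},
Monatsh. Math. \textbf{93} (1982), 211--223.

\bibitem{schmidt4}
W.~M. Schmidt,
\emph{On cubic polynomials IV. Systems of rational equations},
Monatsh. Math. \textbf{93} (1982), 329--348.

\bibitem{warning}
E.~Warning,
\emph{Bemerkung zur vorstehenden Arbeit von Herrn Chevalley},
Abh. Math. Sem. Univ. Hamburg \textbf{11} (1935), 76--83.

\end{thebibliography}

\end{document}
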